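\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\h}{\mathfrak h}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IM}{IM}
\DeclareMathOperator{\IC}{IC}
\numberwithin{equation}{section}

\begin{document}
\title{Decomposition of Kuga motives of Hodge type}
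\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Shimura variety of Hodge type with group $G$, and let $A\to S$ be its abelian scheme. Beyond the PEL case, the isotypic projectors of $G$ are in general not known to be algebraic on the fibres of the powers of $A$. We show that the projectors they induce on the cohomology of the total spaces, and on intersection cohomology, are nevertheless algebraic. The only proviso is that, in type $D$, representations exchanged by the outer automorphism are kept together. We deduce, without assuming the Hodge conjecture, the existence of Grothendieck motives for automorphic forms of every cohomological weight on every Shimura variety of Hodge type. We also deduce that the Casimir class of a Kuga--Satake family of any dimension becomes algebraic after multiplication by one divisor class of the base.
\end{abstract}

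\maketitle
\tableofcontents

\section{Introduction}

Let $(G,\mathcal X)$ be a Shimura datum of Hodge type, with symplectic representation $V$. Let $S$ be the canonical model, over the reflex field $E$, of the Shimura variety of some neat level $K$. Denote by $S^*$ its Baily--Borel compactification and by $A\to S$ the abelian scheme given by $V$. The canonical construction attaches a local system $\mu(U)$ to each representation $U$ of $G$.

In \cite{Anc}, Ancona proves that decompositions under the Lefschetz group of $A$ lift to relative Chow motives. For data of PEL type this makes $\mu(U)$ motivic, which is the first step in Wildeshaus' construction of motives for automorphic forms \cite{Wi09,Wi17}. For other data of Hodge type the group $G$ can be much smaller than the Lefschetz group. This happens for Mumford's families and for the groups $\mathrm{GSpin}(m,2)$ with $m$ large. The projectors defined by $G$ are then exceptional Hodge classes on powers of the fibres of $A$, and their algebraicity is in general an open case of the Hodge conjecture.

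We show that this obstacle disappears after taking cohomology over $S$. Say that two irreducible representations of $G_{\Qb}$ are \emph{associated} if they have the same central character and their highest weights differ only by exchanging the two half-spin nodes in some simple factors of type $D_m$, $m\geq4$ (see \ref{classical} for $D_4$). If $G$ has no factor of type $D$, associated means isomorphic. Put $W_n=(V^\vee)^{\otimes n}\otimes\Qb$. For a class $c$ of associated representations, let $e_c\in\End_G(W_n)$ be the projector onto the sum of the isotypic components belonging to $c$.

\begin{thm}\label{main}
For all $n$ and $c$, the endomorphism $e_c$ of the direct summand
\[H^*(S(\C),\mu(W_n))\subset H^{*+n}(A^n(\C),\Qb)\]
is induced by an algebraic cycle on $A^n_\C\times A^n_\C$ which is proper over both factors. The endomorphism $e_c$ of $\IH^*(S^*(\C),\mu(W_n))$ is induced by an endomorphism, defined over $E$, of Wildeshaus' intersection motive.
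\end{thm}

For $S$ compact this is a case of the Hodge conjecture for the square of the Kuga variety $A^n$. It also produces cycles on $A^n$ itself. Here is an example.

\begin{cor}\label{KS}
Let $Y$ be a rational quadratic space of signature $(m,2)$ with $m\geq 1$. Let $G=\mathrm{GSpin}(Y)$, and let $A$ be the Kuga--Satake abelian scheme. Denote by $\kappa\in Y\otimes Y\subset\End(V)^{\otimes2}$ the inverse of the bilinear form, and by $\eta$ the class of the tautological line bundle on $S$. Then $\kappa\cdot\eta$ is an algebraic class on $A^4_\C$.
\end{cor}

Our main application is to automorphic forms. For an irreducible smooth representation $\pi$ of $G(\A_f)$ over $\Qb$, put
\[\IH^*(U)[\pi]=\Hom_{\Qb[K\backslash G(\A_f)/K]}\bigl(\pi^K,\IH^*(S^*,\mu(U))\bigr),\]
in Betti or in $\ell$-adic cohomology.

\begin{thm}\label{motives}
Let $U$ be an irreducible representation of $G_{\Qb}$. There are integers $m(U')\geq0$, with $m(U)\geq1$, such that for every $\pi$ the sum
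\[\bigoplus_{U'\text{ associated with }U}\IH^*(U')[\pi]^{\oplus m(U')}\]
is, up to a shift of degrees, the realization of a Grothendieck motive over $E$ with coefficients in $\Qb$.

Suppose that each simple factor of type $D$, if there is any, has a half-spin representation occurring in $V_\C$. Then, for a set of highest weights of density one, $\IH^*(U)[\pi]$ itself is the realization of such a motive.
\end{thm}

This extends to all data of Hodge type the construction made by Scholl \cite{Sch} for elliptic modular forms, and by Ancona and Wildeshaus for PEL data.

\begin{rem}
These statements fall short of a lift of $\mu$ to relative Chow motives. We do not prove that $e_c$ is algebraic on the fibres of $A^n\to S$. Our cycles are idempotent modulo homological equivalence, and we do not know that they are so modulo rational equivalence. In type $D$ we cannot in general separate associated representations.
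\end{rem}

\begin{rem}
Outside the PEL case, Torzewski \cite{Tor} lifts $\mu$ on representations of Hodge type $\{(-1,0),(0,-1)\}$. Cavicchi \cite{Cav} studies the motivic Hecke algebra for PEL data. The Hodge conjecture has been proved for abelian fourfolds by Markman \cite{Mar}, and a proof for CM abelian varieties has been announced in \cite{OAI}. These results do not cover the general fibre of an arbitrary family of Hodge type, and we do not use them. The work closest in method is that of Morel and Suh \cite{MS}. They use Hecke operators, and Arthur's conjectures, to separate even from odd cohomology for a given motivic coefficient system.
\end{rem}

\begin{para}\textbf{Strategy of proof.}
A relative correspondence lies over the diagonal of $S\times S$. We allow instead cycles lying over the correspondences given by $G^{\ad}(\Q)^+$. Such cycles act on automorphic forms by left translation, whereas $U$ is read off from the infinitesimal character. So we must show that rational left translations detect the infinitesimal character.

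For many classical groups this follows from the endoscopic classification or from the doubling method. We need it for spin groups and for all inner forms, and we give a uniform argument. We put the simply connected cover of $G^{\der}$ inside a Levi subgroup of a larger group and use the product formula for Plancherel measures. The real factor in this formula is a polynomial in the infinitesimal character, up to a periodic function. Comparing local Plancherel measures through the product formula is a known technique; see Shahidi \cite{Sha} and Mui\'c--Savin \cite{MuS}.
\end{para}

\begin{para}\textbf{Organization of the text.}
Section 2 recalls the intersection motive and explains how correspondences act on it. Section 3 constructs the correspondences we use. Sections 4 and 5 contain the automorphic argument. Theorem \ref{main} is proved in Section 6, Corollary \ref{KS} in Section 7, and Theorem \ref{motives} in Section 8.
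\end{para}

\begin{para}\textbf{Notation.}
We regard $\Qb$ as a subfield of $\C$. Cycles and motives have coefficients in $\Qb$. A Grothendieck motive is a motive for homological equivalence. We write $A^n$ for the fibre power over $S$, and $\mathcal X^+$ for a connected component of $\mathcal X$. The simply connected cover of $G^{\der}$ is denoted by $H$. The group $H(\R)$ is connected, and $\mathcal X^+$ is its symmetric space. We put $G^{\ad}(\Q)^+=G^{\ad}(\Q)\cap G^{\ad}(\R)^0$. Twists by powers of the similitude character are written as Tate twists.
\end{para}

\section{The motive of a Kuga family}

\begin{para}\textbf{Relative motives.}
Let $\h^1(A)$ be the relative Chow motive of Deninger and Murre \cite{DM}, and put $\h_n=\h^1(A)^{\otimes n}$. It is a summand of the relative motive of $A^n$, and its realization is $\mu(W_n)$ in degree $n$. The functor $\h^1$ is contravariant and additive. Hence, for abelian schemes $B,B'$ over a smooth base, an element of $\Hom(B,B')\otimes\Qb$ induces a morphism $\h^1(B')^{\otimes n}\to\h^1(B)^{\otimes n}$.
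\end{para}

Over a possibly singular base, a Chow motive means a constructible Beilinson motive of weight zero for the weight structure of \cite{Heb,Bon}. The next theorem requires the connected centre of $G$ to be isogenous to the product of a split torus and a torus which is compact over $\R$. This holds for data of Hodge type.

\begin{thm}[Wildeshaus \cite{Wi17}]\label{Wild}
There is a Chow motive $\mathcal N$ over $S^*$ which restricts to $\h_n$ on $S$, and whose Betti and $\ell$-adic realizations are the intermediate extensions of those of $\h_n$. Its direct image $\IM_n$ is a Chow motive over $E$, with realization $\IH^{*-n}(S^*,\mu(W_n))$.
\end{thm}

We shall also use Zucker's conjecture, proved in \cite{Loo,SS}. It says that the complex of sheaves of $L^2$ forms on $S^*(\C)$ with values in $\mu(W_n)$ represents the intersection complex.

\begin{defin}
An \emph{\'etale correspondence} is a triple $(p,q,u)$ of the following kind. The maps $p,q:S'\to S_\C$ are finite \'etale, and extend to finite morphisms $\bar p,\bar q:S'^*\to S^*_\C$ on a common normal compactification of $S'$. The map $u:q^*\h_n\to p^*\h_n$ is a morphism of Chow motives over $S'$.
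\end{defin}

An \'etale correspondence acts by $p_*uq^*$ on ordinary cohomology and on $L^2$-cohomology, hence on intersection cohomology. The morphism $u$ is represented by a cycle on $q^*A^n\times_{S'}p^*A^n$. The image of this cycle in $A^n_\C\times A^n_\C$ is proper over both factors, and it induces $p_*uq^*$ on ordinary cohomology.

\begin{lem}\label{extend}
Let $\varepsilon$ be the endomorphism of $\IH^*(S^*(\C),\mu(W_n))$ given by a $\Qb$-linear combination of \'etale correspondences.
\begin{enumerate}[(i)]
\item It is induced by an endomorphism of $(\IM_n)_\C$.
\item If it commutes with $\mathrm{Gal}(\Qb/E)$ on $\ell$-adic cohomology, it is induced by an endomorphism of $\IM_n$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider one triple $(p,q,u)$, and let $i$ be the inclusion of the boundary of $S'^*$. Localization gives an exact sequence
\[\Hom(\bar q^*\mathcal N,\bar p^!\mathcal N)\to\Hom(q^*\h_n,p^*\h_n)\to\Hom(i^*\bar q^*\mathcal N,i^!\bar p^!\mathcal N[1]).\]
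In the last group the source has weights $\leq0$ and the target has weights $\geq1$, so the group vanishes. Thus $u$ extends to a morphism $\bar u$. Since $\bar p$ and $\bar q$ are proper, $\bar u$ and the adjunction maps give an endomorphism of $(\IM_n)_\C$.

Let $\IC$ be the intersection complex, normalized to be perverse. As $\bar p$ and $\bar q$ are finite, $i^*\bar q^*\IC$ lies in perverse degrees $\leq-1$ and $i^!\bar p^!\IC$ in perverse degrees $\geq1$. Hence a morphism $\bar q^*\IC\to\bar p^!\IC$ is determined by its restriction to $S'$. The realization of $\bar u$ therefore coincides with the morphism given by pull-back and trace of $L^2$ forms.

(ii) A cycle over $\C$ is homologous to a cycle defined over $\Qb$. The average of the Galois conjugates of the latter is defined over $E$. It has the same $\ell$-adic realization, and hence the same Betti realization.
\end{proof}

\section{The commensurator}

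Let $\mathcal C$ be the group of elements of $G(\Qb)$ whose image in the adjoint group lies in $G^{\ad}(\Q)^+$. It acts on $\mathcal X^+$ and on every representation $U$ of $G_{\Qb}$, hence on $U$-valued differential forms on $\mathcal X^+$. Conjugation by an element of $\mathcal C$ is an automorphism of $G$, and of $H$, defined over $\Q$. In particular it permutes the congruence subgroups of $H(\Q)$.

Let $S^0=\Gamma_0\backslash\mathcal X^+$ be a component of $S(\C)$, with $\Gamma_0\subset G(\Q)$. Choose a neat congruence subgroup $\Gamma\subset H(\Q)$ which maps into $\Gamma_0$. Its image has finite index.

The following lemma is a variant of Kisin's twisting of abelian schemes by the adjoint group \cite[\S3]{Kis}.

\begin{lem}\label{comm}
Let $\gamma\in\mathcal C$, and let $\Gamma'\subset\Gamma\cap\gamma\Gamma\gamma^{-1}$ be a congruence subgroup. Put $S'=\Gamma'\backslash\mathcal X^+$, and let $p,q:S'\to S^0$ be induced by the identity and by $\gamma^{-1}$. There is an \'etale correspondence $(p,q,u)$ such that $uq^*$ is the action of $\gamma$ on $W_n$-valued forms.
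\end{lem}

\begin{proof}
The maps $p$ and $q$ are finite \'etale, and extend to finite maps of Baily--Borel compactifications \cite{BB}. Consider
\[I=\{a\in\End(V):\ a\,g=(\gamma^{-1}g\gamma)\,a\ \text{ for all }g\in G\}.\]
These linear conditions are defined over $\Q$, because $g\mapsto\gamma^{-1}g\gamma$ is. Therefore $\gamma^{-1}\in I\otimes\Qb$.

Let $a\in I$. Taking $g$ in the image of $\Gamma'$ shows that $a$ is a morphism of local systems $p^*\mu(V)\to q^*\mu(V)$. Taking $g$ in the image of the Deligne torus under a point of $\mathcal X^+$ shows that it respects the Hodge structures. By \cite[4.4.3]{De71}, it comes from $\Hom(p^*A,q^*A)\otimes\Q$. So $\gamma^{-1}$ is an element of $\Hom(p^*A,q^*A)\otimes\Qb$, and we take $u=\h^1(\gamma^{-1})^{\otimes n}$.
\end{proof}

\section{A product formula}

In this section $H^+$ is any connected reductive group over $\Q$, and $P=LN$ is a parabolic subgroup with Levi factor $L$. Fix a Cartan subalgebra $\mathfrak t$ of $\Lie L_\C$. Let $\Phi$ be the set of its roots in $\Lie N_\C$, and put $\mathfrak x=X^*(L_\C)\otimes\C\subset\mathfrak t^*$. For $\Lambda\in\mathfrak t^*$, define a polynomial on $\mathfrak x$ by
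\[D_\Lambda(\xi)=\prod_{\alpha\in\Phi}\langle\Lambda+\xi,\alpha^\vee\rangle.\]
It depends only on the orbit of $\Lambda$ under the Weyl group of $L$.

\begin{prop}\label{product}
Let $\Pi$ and $\Pi'$ be irreducible automorphic representations of $L(\A)$, with infinitesimal characters $\Lambda$ and $\Lambda'$. If $\Pi_p\cong\Pi'_p$ for almost all $p$, then $D_\Lambda=D_{\Lambda'}$.
\end{prop}

\begin{proof}
\emph{Intertwining operators.} Let $\delta=\det(\mathrm{Ad}\,|\Lie N)$. This is a rational character of $L$, and $\langle\delta,\alpha^\vee\rangle$ is a positive integer for $\alpha\in\Phi$. By \cite{Lan}, $\Pi$ is a constituent of $\Ind_Q^L\tau$, where $Q$ is a parabolic subgroup of $L$ and $\tau$ is a cuspidal representation of a Levi factor $M$ of $Q$. Induction is normalized, so we may take $\Lambda$ to be the infinitesimal character of $\tau_\infty$.

Put $\tau_s=\tau\otimes|\delta|^s$, and let $\bar N$ be opposite to $N$. Integration over $\bar N(\A)$ and over $N(\A)$ defines operators
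\[J(s):\Ind_{QN}^{H^+}\tau_s\to\Ind_{Q\bar N}^{H^+}\tau_s,\qquad \bar J(s):\Ind_{Q\bar N}^{H^+}\tau_s\to\Ind_{QN}^{H^+}\tau_s.\]
The first converges for $\operatorname{Re}s\gg0$ and the second for $\operatorname{Re}s\ll0$. As functions of all unramified twists of $\tau$, they continue meromorphically and are inverse to each other \cite[II.1.6, IV.1.10]{MW}. By convergence, the line $\{\tau_s\}$ is not contained in the polar set of either. So $\bar J(s)J(s)=1$ as meromorphic functions of $s$.

The local operators $J_v(s)$ and $\bar J_v(s)$ are meromorphic for the same reason. Their composite is a scalar $j_v(s)$ \cite[\S\S1--2]{Art}. For a prime $p$, the function $j_p(s)$ is rational in $p^{-s}$ \cite[IV.1.1]{Wal}. Define $j'_v(s)$ in the same way from $\Pi'$.

Let $\Sigma$ be a large finite set of places containing $\infty$. On vectors which are spherical outside $\Sigma$ we have
\[J(s)=c(s)\bigotimes_{v\in\Sigma}J_v(s),\qquad \bar J(s)=\bar c(s)\bigotimes_{v\in\Sigma}\bar J_v(s).\]
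The functions $c$ and $\bar c$ are meromorphic, and each is an Euler product on a half-plane. By the Gindikin--Karpelevich formula, their factors at $p$ depend only on the Satake parameter of $\Pi_p$. They are therefore the same for $\Pi$ and $\Pi'$. We obtain
\begin{equation}\label{eq:prod}
\prod_{v\in\Sigma}j_v(s)=\frac1{c(s)\bar c(s)}=\prod_{v\in\Sigma}j'_v(s).
\end{equation}

\emph{The real factor.} Let $\rho_s$ be the representation of the Weil group of $\R$ obtained by composing the parameter of $\tau_{s,\infty}$ with the adjoint action of ${}^LM$ on the dual of the unipotent radical $N$. The weights of this action are the $\alpha^\vee$, $\alpha\in\Phi$. Langlands' normalization of real intertwining operators, proved in \cite[Theorem 2.1 and \S3]{Art}, gives
\[j_\infty(s)=C\,\frac{L(0,\rho_s)\,L(0,\rho_s^\vee)}{L(1,\rho_s)\,L(1,\rho_s^\vee)}\]
for a nonzero constant $C$. On $\C^\times$, the representation $\rho_s$ is a sum of characters $z^a\bar z^b$, where $a$ runs through the numbers $\langle\Lambda+s\delta,\alpha^\vee\rangle$.

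A two-dimensional constituent, induced from $z^a\bar z^b$ with $a-b>0$, contributes
\[\frac{\Gamma_\C(a)\Gamma_\C(-b)}{\Gamma_\C(1+a)\Gamma_\C(1-b)}=-\frac{4\pi^2}{ab}.\]
A character $\mathrm{sgn}^\epsilon|\cdot|^a$, with $\epsilon\in\{0,1\}$, contributes
\[\frac{\Gamma_\R(\epsilon+a)\Gamma_\R(\epsilon-a)}{\Gamma_\R(1+\epsilon+a)\Gamma_\R(1+\epsilon-a)}.\]
By the reflection formula this is a nonzero constant times $a^{-1}\tan(\pi a/2)^{2\epsilon-1}$. Consequently $j_\infty(s)D_\Lambda(s\delta)$ is a nonzero meromorphic function of period $2$.

\emph{Comparison.} Put $R(s)=D_\Lambda(s\delta)/D_{\Lambda'}(s\delta)$, a rational function which tends to $1$ at infinity. By \eqref{eq:prod}, it is the product of a function of period $2$ and of
\[f(s)=\prod_{p\in\Sigma,\ p\neq\infty}j_p(s)/j'_p(s).\]
For real $s\to+\infty$ we have $f(s)=C'\beta^s(1+O(2^{-s}))$, with $C'\neq0$ and $\beta>0$. Hence
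\[R(s+2)/R(s)=\beta^2+O(2^{-s}).\]
The left side is rational and tends to $1$. It converges exponentially fast, so it is identically $1$. A periodic rational function is constant, and therefore $R=1$. In particular $D_\Lambda(0)=D_{\Lambda'}(0)$.

\emph{Twisting.} Let $T=L/L^{\der}$. Twisting $\Pi$ and $\Pi'$ by the same character of $T(\Q)\backslash T(\A)$, we get $D_\Lambda(\xi)=D_{\Lambda'}(\xi)$ whenever $\xi$ is the differential of such a character. It remains to see that these $\xi$ are Zariski dense in $\mathfrak x$.

Let $K_T\subset T(\A_f)$ be compact open, and let $\Delta$ be the discrete subgroup of $T(\R)^0$ formed by the rational points lying in $K_T$. Every unitary character of $T(\R)^0/\Delta$ extends to $T(\Q)\backslash T(\A)/K_T$. The group $T(\R)^0/\Delta$ is the quotient of $\Lie T(\R)$ by a discrete subgroup. So the differentials of its unitary characters contain a full lattice of $i\Lie T(\R)^*$, which is Zariski dense in $\mathfrak x$.
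\end{proof}

\section{The Levi subgroup $L$}

\begin{para}\label{classical}\textbf{Classical groups.}
Write $H=\prod_i\mathrm{Res}_{F_i/\Q}H_i$ with $H_i$ absolutely almost simple. By \cite[2.3.7--2.3.8]{De79}, each $H_i$ has type $A$, $B$, $C$ or $D$. Type $A_m$ with $m\geq2$ is outer, and type $D_4$ is not trialitarian. Hence $H_i$ is the simply connected group attached to a nondegenerate hermitian or skew-hermitian space $Y_i$ over a division algebra with involution $D_i$ \cite[\S26]{KMRT}. We treat type $A_1$ as $C_1$, and type $A_3$ as unitary.

We fix such descriptions. In each factor of $H_\C$ of type $D_m$, including $D_4$, this singles out two half-spin nodes. Let $\Theta$ be the group of diagram automorphisms generated by their exchanges, one factor at a time. It acts on weights and on infinitesimal characters.

Let $H_i^+$ be the simply connected group attached to the orthogonal sum of $Y_i$ and a hyperbolic plane over $D_i$. The stabilizer of an isotropic line in this plane is a parabolic subgroup. Its Levi factor has derived group $H_i\times\mathrm{SL}_1(D_i)$. Restricting scalars and taking products gives groups $H^+\supset P=LN$ over $\Q$, with
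\[L^{\der}=H\times H'\]
and $H'$ simply connected. Let $Z$ be the connected centre of $L$.
\end{para}

\begin{lem}\label{roots}
Suppose that $\Lambda$ and $\Lambda'$ define the same infinitesimal characters of $Z$ and of $H'$, and that $D_\Lambda=D_{\Lambda'}$. Then the infinitesimal characters of $H$ which they define are conjugate under $\Theta$.
\end{lem}

\begin{proof}
The polynomial $D_\Lambda$ is a product, over the simple factors of $H^+_\C$, of polynomials in disjoint sets of variables. Their terms of highest degree do not depend on $\Lambda$. We may therefore treat one factor. Let $d$ be the degree of the corresponding division algebra.

In types $B$, $C$ and $D$, write $\Lambda=(x_1,\dots,x_d;y_1,\dots,y_m)$ in the usual coordinates. Then $\xi=(t,\dots,t;0,\dots,0)$, and we may take $\Lambda'=(x;y')$ with the same $x$. The factors of $D_\Lambda$ which involve $y$ are the $t+x_a\pm y_b$. Put $F_y(t)=\prod_b(t^2-y_b^2)$.

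In type $A$, write $\Lambda=(x;y;z)$ with blocks of sizes $d,m,d$ and with $\sum y_b=0$. Then $\xi=(t,\dots,t;0,\dots,0;t',\dots,t')$, and we may take $\Lambda'=(x;y';z)$. The factors which involve $y$ are the $t+x_a-y_b$ and the $y_b-z_a-t'$. Put $F_y(t)=\prod_b(t-y_b)$.

In both cases, cancel the factors not involving $y$ and compare monic polynomials in $t$. This gives
\[\prod_{a=1}^d\frac{F_y(t+x_a)}{F_{y'}(t+x_a)}=1.\]
If $F_y/F_{y'}=1+\beta t^{-k}+\cdots$ with $\beta\neq0$, the left side would be $1+d\beta t^{-k}+\cdots$. Hence $F_y=F_{y'}$. So $y'$ is a permutation of $y$ in type $A$, and a signed permutation of $y$ in the other types. These operations form the Weyl group in types $A$, $B$, $C$, and its extension by the exchange of half-spin nodes in type $D$.
\end{proof}

Let $\mathcal C_H$ be the group of elements of $H(\R)$ whose image in $G^{\ad}$ is rational. It is contained in $H(\Qb)$ and maps to $\mathcal C$. It acts on functions on $H(\R)$ by left translation.

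\begin{prop}\label{separate}
Let $\Gamma\subset H(\Q)$ be a congruence subgroup, and let $o$ be a $\Theta$-orbit of infinitesimal characters. Let $\varphi_1,\dots,\varphi_k$ be automorphic forms on $\Gamma\backslash H(\R)$, each having a generalized infinitesimal character. Put $\epsilon_j=1$ if that of $\varphi_j$ lies in $o$, and $\epsilon_j=0$ otherwise. Then there is $t\in\C[\mathcal C_H]$ such that $t\varphi_j=\epsilon_j\varphi_j$ for all $j$.
\end{prop}

\begin{proof}
The centre of $H(\R)$ is finite and contained in $\mathcal C_H$. Using the idempotents of its group algebra, we may assume that it acts on all the $\varphi_j$ through one character $\omega$.

Choose a compact open subgroup $K_0\subset L(\A_f)$ with $K_0\cap L^{\der}(\Q)\subset\Gamma\times H'(\Q)$. Choose a torsion-free arithmetic subgroup $\Delta\subset Z(\Q)$ contained in $K_0$ and in $Z(\R)^0$. The group $Z(\R)^0\cap L^{\der}(\R)$ is finite, and its product with $\Delta$ is direct and discrete. So there is a unitary character $\chi$ of $Z(\R)^0$ which is trivial on $\Delta$ and is given by $(h,h')\mapsto\omega(h)$ on this finite group. Extend each $\varphi_j$ to $L(\R)^0=Z(\R)^0H(\R)H'(\R)$ by
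\[\varphi_j(zhh')=\chi(z)\varphi_j(h).\]

By Chevalley's theorem on units \cite{Che}, the image of $\Delta$ in the torus $L/L^{\der}$ contains a congruence subgroup. Hence, for a small enough compact open subgroup $K_1\subset K_0$,
\[L(\Q)\cap K_1\subset\Delta\cdot(\Gamma\times H'(\Q)).\]
We can therefore define an automorphic form $\Phi_j$ on $L(\A)$ by
\[\Phi_j(\gamma gk)=\varphi_j(g)\qquad(\gamma\in L(\Q),\ g\in L(\R)^0,\ k\in K_1),\]
and by $\Phi_j=0$ outside $L(\Q)L(\R)^0K_1$. The $\Phi_j$ have generalized infinitesimal characters, and these agree on $Z$ and on $H'$.

Let $\mathbb T$ be the spherical Hecke algebra of $L$ away from a finite set of primes, outside which $K_1$ is hyperspecial. By Harish-Chandra's finiteness theorem, each module $\mathbb T\Phi_j$ is finite-dimensional. Let $\mathfrak m$ be a maximal ideal in its support, and choose a nonzero form in $\mathbb T\Phi_j$ killed by $\mathfrak m$. The representation generated by this form has an irreducible quotient. That quotient is automorphic, has Hecke eigenvalues $\mathfrak m$, and has the infinitesimal character of $\Phi_j$.

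By Proposition \ref{product} and Lemma \ref{roots}, the supports of $\mathbb T\Phi_j$ and $\mathbb T\Phi_{j'}$ are thus disjoint whenever $\epsilon_j\neq\epsilon_{j'}$. The Chinese remainder theorem gives $T\in\mathbb T$ with $T\Phi_j=\epsilon_j\Phi_j$ for all $j$.

Write $(T\Phi)(g)=\sum_ic_i\Phi(gk_i)$ with $k_i\in L(\A_f)$, and take $g\in H(\R)$. The term $\Phi_j(gk_i)$ vanishes unless $k_i\in\gamma_iK_1$ for some $\gamma_i\in L(\Q)\cap L(\R)^0$. In that case write $\gamma_i=z_ih_ih_i'$ in $L(\R)^0$. Then
\[\Phi_j(gk_i)=\varphi_j(\gamma_i^{-1}g)=\chi(z_i)^{-1}\varphi_j(h_i^{-1}g).\]
The elements $h_i$ and $\gamma_i$ have the same image under the rational map $L\to H^{\ad}=G^{\ad}$, so $h_i\in\mathcal C_H$. Take $t=\sum c_i\chi(z_i)^{-1}h_i$, summed over these $i$.
\end{proof}

\section{The decomposition theorem}

\begin{thm}\label{key}
For all $n$ and $c$, there is a $\Qb$-linear combination of \'etale correspondences which acts as $e_c$ on both $H^*(S(\C),\mu(W_n))$ and $\IH^*(S^*(\C),\mu(W_n))$.
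\end{thm}

\begin{proof}
Both spaces are finite-dimensional, and all the operators involved are defined over $\Qb$. So it suffices to find a $\C$-linear combination. We may work on one component $S^0$, with $\Gamma$ as in Section 3.

Write $W_n$ as a sum of irreducible representations $U$. Let $K_\infty\subset H(\R)$ be the stabilizer of a point of $\mathcal X^+$, and let $\mathfrak p$ be the tangent space at that point. Lift a $U$-valued form on $\mathcal X^+$ to $H(\R)$, and apply $g^{-1}$ to its value at $g$. This identifies $U$-valued forms with
\[\Hom_{K_\infty}\bigl(\wedge^*\mathfrak p,\ C^\infty(H(\R))\otimes U\bigr).\]
Under this identification $\mathcal C_H$ acts by left translation on $C^\infty(H(\R))$, and trivially on $U$.

By Franke's theorem \cite{Fra}, every class in $H^*(\Gamma\backslash\mathcal X^+,\mu(U))\otimes\C$ is represented by a closed form whose coefficients are automorphic forms. By Wigner's lemma, we may choose these coefficients with the generalized infinitesimal character of $U^\vee$. Classes in $L^2$-cohomology have square-integrable representatives with the same property, since in the hermitian case $L^2$-cohomology is computed by the discrete spectrum \cite{BC}.

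Choose such representatives for bases of both cohomology groups, for every $U$. Apply Proposition \ref{separate} to their finitely many coefficients, with the orbit $o$ determined by the duals of the members of $c$. The resulting element fixes the chosen $U$-valued forms if $U|_H$ is $\Theta$-conjugate to the restriction of a member of $c$, and kills them otherwise.

The centre of $G(\Qb)$ lies in $\mathcal C$, and acts on $U$-valued forms through the central character of $U$. Distinct characters are linearly independent. Multiplying by a suitable element of the group algebra of the centre, we obtain
\[\sum_ic_i\gamma_i\in\C[\mathcal C]\]
which acts as $e_c$ on all the chosen forms.

Put $\Gamma'=\Gamma\cap\bigcap_i\gamma_i\Gamma\gamma_i^{-1}$, and let $(p,q_i,u_i)$ be the correspondences given by Lemma \ref{comm}. On ordinary cohomology and on $L^2$-cohomology of $S^0$ we have $p^*e_c=\sum_ic_iu_iq_i^*$. Therefore
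\[e_c=\frac1{\deg p}\sum_ic_i\,p_*u_iq_i^*.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Theorem \ref{key} and the description of \'etale correspondences by cycles in Section 2. The $\ell$-adic canonical construction is a functor to sheaves on the $E$-scheme $S$, so $e_c$ commutes with $\mathrm{Gal}(\Qb/E)$ on intersection cohomology. The second assertion now follows from Lemma \ref{extend}.
\end{proof}

\section{Consequences}

We call a class in $H^*(S(\C),\mu(W_n))$ algebraic if it is algebraic on $A^n_\C$, and we omit Tate twists. The trivial representation is associated only with itself. The same holds for each power of the similitude character. For $n=2k$, let $\mathrm{av}$ be the projector of $W_n$ onto the $G$-invariants of $W_n(k)$.

\begin{cor}\label{average}
The projectors $e_c$ take algebraic classes to algebraic classes.

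In particular, let $\iota:Z\to S_\C$ be a proper morphism from a smooth connected variety, and let $\beta\in H^0(Z,\iota^*\mu(W_{2k}))$ be the class of a cycle on $\iota^*A^{2k}$. Then $\mathrm{av}(\beta)$ extends to a flat section over the component of $S_\C$ containing $\iota(Z)$, and $\mathrm{av}(\beta)\cdot\iota_*[Z]$ is algebraic.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{main}. The section $\mathrm{av}(\beta)$ takes values in a subsystem which is constant on each component, so it extends.

The class $\iota_*\beta$ is algebraic. Indeed, we first apply to the cycle the projector defining $\h_{2k}$, and then push it forward. Gysin maps are functorial in the coefficients, so the projection formula gives
\[\mathrm{av}(\iota_*\beta)=\iota_*(\mathrm{av}(\beta))=\mathrm{av}(\beta)\cdot\iota_*[Z].\]
The left side is algebraic by the first assertion.
\end{proof}

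\begin{proof}[Proof of Corollary \ref{KS}]
Here $V$ is the Clifford algebra of $Y$, on which $Y$ acts by left multiplication. A vector $x\in Y$ with $(x,x)>0$ defines a special divisor $\iota:Z_x\to S^0$ on each component $S^0$. Over $Z_x$, the vector $x$ is an endomorphism of $A$ up to isogeny. So $x\otimes x$ is the class of a cycle on $\iota^*A^4$.

The invariants in $Y\otimes Y$ are spanned by $\kappa$. Contracting with the bilinear form gives
\[\mathrm{av}(x\otimes x)=\frac{(x,x)}{m+2}\,\kappa.\]
By Corollary \ref{average}, the class $\kappa\cdot\iota_*[Z_x]$ is algebraic.

It remains to see that $\eta$ lies in the span of the classes $\iota_*[Z_x]$. By Kudla and Millson \cite{KM}, the generating series of special divisors is a modular form of weight $1+m/2$ with values in $H^2(S(\C),\C)$. Its constant term is a nonzero multiple of $\eta$. A linear form which kills all special divisors turns this series into a constant modular form of positive weight. Such a form is zero, so the linear form kills $\eta$.
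\end{proof}

\section{Coda: motives attached to automorphic forms}

To prove Theorem \ref{motives} we still have to control multiplicities. Fix a maximal torus $T$ and a Borel subgroup of $G_{\Qb}$, and write $U_\lambda$ for the representation of highest weight $\lambda$. Densities are taken among the dominant weights in large balls of $X^*(T)\otimes\R$.

Let $V_1,\dots,V_r$ be the distinct irreducible constituents of $V^\vee\otimes\Qb$, and let $\Omega_k$ be the set of weights of $V_k$. The $V_k$ are minuscule \cite[1.3.7, 2.3.7]{De79}, so their weights have multiplicity one. Let $\Theta$ act on $X^*(T)\otimes\Q$, trivially on the central part. Let $\Theta_V\subset\Theta$ be the subgroup preserving every $\Omega_k$. It is generated by the exchanges in those factors of type $D$ for which no half-spin representation occurs in $V_\C$.

\begin{lem}\label{mult}
For $\lambda$ in a set of density one, there is a summand $R$ of a Tate twist of some $W_n$ with the following properties.
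\begin{enumerate}[(i)]
\item It is cut out by an idempotent in the algebra generated by the permutations and by $\End_G(V)$ acting on the factors.
\item It contains $U_{\theta\lambda}$ exactly once for $\theta\in\Theta_V$, and it contains no other representation associated with $U_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega$ be the disjoint union of the $\Omega_k$. Since $V$ is faithful, the map
\[\sigma:\Z^\Omega\to X^*(T),\qquad a\mapsto\sum_wa_ww,\]
is surjective. For $\nu\in X_*(T)\otimes\R$, put $x(\nu)=(\langle w,\nu\rangle)_w\in\R^\Omega$. The quadratic form $|x(\nu)|^2$ is positive definite and invariant under the Weyl group. It is therefore an orthogonal sum over the centre and the simple factors, and on each simple factor it is a multiple of the Killing form. In particular it is $\Theta$-invariant.

Given a dominant $\lambda$, there is a unique $\nu$ with $\sigma(x(\nu))=\lambda$. This $\nu$ is dominant, and $\langle\lambda,\nu\rangle=|x(\nu)|^2$. The kernel of $\sigma$ is a lattice in the kernel of $\sigma\otimes\R$. So there is a constant $C$, independent of $\lambda$, and an element $a\in\Z^\Omega$ with
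\[\sigma(a)=\lambda,\qquad |a-x(\nu)|\leq C.\]
Let $R_k$ be the irreducible representation of $\GL(V_k)$ with extremal weight $(a_w)_{w\in\Omega_k}$, and put $R=\bigotimes_kR_k$. Each $R_k$ is a Schur functor of $V_k$ tensored with a power of $\det V_k^\vee$. Both $V_k$ and $V_k^\vee$ are summands of Tate twists of $V^\vee\otimes\Qb$. This gives (i).

Outside a set of density zero, we have $|\langle w-w',\nu\rangle|>2C$ for all distinct $w,w'$ in the same $\Omega_k$. Then the $a_w$ are ordered in the same way as the $\langle w,\nu\rangle$. So the largest eigenvalue of $\nu$ on $R$ is simple, and its eigenline has weight $\lambda$. Every root is a difference $w-w'$, so $\nu$ is regular and this line is killed by the positive root vectors. Hence $U_\lambda$ occurs exactly once in $R$. The character of $R$ is $\Theta_V$-invariant, so the same holds for $U_{\theta\lambda}$ with $\theta\in\Theta_V$.

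Finally, let $\theta\in\Theta\setminus\Theta_V$, and suppose that $\theta\lambda$ is a weight of $R$. The weights of $R$ in $\Z^\Omega$ lie in the convex hull of the $sa$, where $s$ runs through the permutations of $\Omega$ preserving each $\Omega_k$. For some such $s$ we therefore have
\[|x(\nu)|^2=\langle\theta\lambda,\theta\nu\rangle\leq sa\cdot x(\theta\nu)\leq sx(\nu)\cdot x(\theta\nu)+C|x(\nu)|.\]
It follows that
\[|sx(\nu)-x(\theta\nu)|^2\leq2C|x(\nu)|.\]
The linear map $\nu\mapsto sx(\nu)-x(\theta\nu)$ is nonzero, because $\theta\notin\Theta_V$. So this inequality holds only on a set of density zero. There are finitely many pairs $(s,\theta)$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{motives}]
Since $V$ is faithful and $V\cong V^\vee(1)$, the representation $U$ occurs in a Tate twist of some $W_n$. After twisting we may assume that it occurs in $W_n$. Let $c$ be its class, and let $m(U')$ be the multiplicity of $U'$ in $W_n$.

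The Hecke algebra $\Qb[K\backslash G(\A_f)/K]$ acts on $\IH^*(S^*,\mu(W_n))$ by \'etale correspondences, and it commutes with the Galois group and with $\End_G(W_n)$. By Lemma \ref{extend}, it acts through endomorphisms of $\IM_n$. The action is semisimple, since intersection cohomology is computed by the discrete spectrum.

If $\pi^K$ does not occur, take the zero motive. Otherwise choose an element $e_\pi$ of the Hecke algebra which acts as an idempotent of rank one on $\pi^K$, and as zero on the other simple modules that occur. By Theorem \ref{main}, the idempotent $e_ce_\pi$ is induced by an endomorphism of $\IM_n$ defined over $E$. Its image is a Grothendieck motive with realization
\[\bigoplus_{U'\in c}\IH^*(U')[\pi]^{\oplus m(U')}.\]
This proves the first assertion.

Now let $U=U_\lambda$ with $\lambda$ as in Lemma \ref{mult}, and take the $n$ and the Tate twist given there. The idempotent $e_R$ defining $R$ comes from an endomorphism of $\h_n$ over $S_\C$, namely an element of the algebra constructed in \cite{Anc}. By Lemma \ref{extend}, applied with $p=q=\mathrm{id}$, it is induced by an endomorphism of $\IM_n$. It commutes with $e_c$ and $e_\pi$ on cohomology. The image of $e_Re_ce_\pi$ is a Grothendieck motive with realization
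\[\bigoplus_{\lambda'\in\Theta_V\lambda}\IH^*(U_{\lambda'})[\pi].\]
Under the hypothesis of the second assertion the group $\Theta_V$ is trivial, and this sum is $\IH^*(U)[\pi]$.
\end{proof}

\end{document}
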